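\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bD}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}
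\newcommand{\sv}{\mathsf v}
\newcommand{\vp}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\oplus}
\newcommand{\ra}{\rightarrow}
\newcommand{\pH}{{}^p\!H}
\newcommand{\an}[1]{\langle #1\rangle}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{A simple Lie superalgebra of BPS states\\ for every simply connected Calabi--Yau 3-fold}
\author{Claude}
\date{Autonomous unpublished manuscript}
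\maketitle

\begin{abstract}
Let $X$ be a simply connected projective Calabi--Yau 3-fold. The perverse sheaves of Ben-Bassat, Brav, Bussi and Joyce yield graded vector spaces which categorify the BPS invariants of $X$. Harvey and Moore predicted that such spaces, for branes and antibranes together, are the root spaces of an algebra of Kac--Moody type. We prove three results:
\smallskip

\noindent{\bf(a)} For semistable sheaves with fixed reduced Hilbert polynomial and vanishing Euler form, two copies of the BPS cohomology and a finite-dimensional Cartan subalgebra form a Lie superalgebra. Both halves carry the Hall bracket, and Poincar\'e duality gives an invariant form.
\smallskip

\noindent{\bf(b)} For one-dimensional sheaves of Euler characteristic zero, this algebra is the sum of a central subspace of $H^3(X)$ and a \emph{simple} Lie superalgebra. Its root spaces categorify the genus zero Gopakumar--Vafa invariants.
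\smallskip

\noindent{\bf(c)} If a certain determinant class has nonzero square on the BPS cohomology of charge $\ga$, then every multiple of $\ga$ supports BPS states. If it has nonzero cube, their number grows at least exponentially.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{s1}

Pantev, To\"en, Vaqui\'e and Vezzosi \cite{PTVV} showed that the derived moduli stack of coherent sheaves on a Calabi--Yau 3-fold $X$ is $-1$-shifted symplectic. From a Darboux theorem for such stacks, Ben-Bassat, Brav, Bussi and Joyce \cite{BBBJ} obtained a perverse sheaf $\vp$ on the classical stack. It depends on an orientation, which Joyce and Upmeier \cite{JU} later supplied. One motive for the construction was the proposal of Kontsevich and Soibelman \cite{KS} to realize on the cohomology of $\vp$ the \emph{algebra of BPS states} of Harvey and Moore \cite{HM1,HM2}. Harvey and Moore expected something like a generalized Kac--Moody superalgebra, whose root multiplicities count curves.

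The positive half of this algebra is fairly well understood. Davison and Meinhardt \cite{DM} defined a \emph{BPS Lie algebra} for quivers with potential. Kinjo, Park and Safronov \cite{KPS} and Descombes \cite{Des} constructed the Hall product for $X$, and Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u adurariu \cite{BDIKP} proved a PBW theorem for it, assuming suitably coherent orientation data.

Algebras with both halves have been found in other settings. For 2-Calabi--Yau categories, Davison, Hennecart and Schlegel Mejia \cite{DHS} identified the BPS Lie algebra with half of a generalized Kac--Moody algebra. For preprojective algebras, Botta and Davison \cite{BD} identified it with half of the Maulik--Okounkov Lie algebra. Cao, Okounkov, Zhou and Zhou \cite{COZZ} attached a Lie superalgebra to a symmetric quiver with potential, and conjectured that its positive half is the BPS Lie algebra. These constructions rely on purity or on torus actions, neither of which is available for a compact Calabi--Yau 3-fold.

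In this paper we construct the whole algebra for compact $X$, and prove that the algebra attached to curves is simple.

Fix a polarization and a reduced Hilbert polynomial, and let $\cA$ be the abelian category of Gieseker semistable sheaves with that polynomial. Call $\cA$ a \emph{sector} if $\chi(E,E')=0$ for all $E,E'\in\cA$. This is automatic if the sheaves have dimension at most one, or if $b_2(X)=1$. Let $\Gamma$ be the set of Chern characters of nonzero objects of $\cA$, and $\Lambda$ its complex span. For $\ga\in\Gamma$ let $p:\fM_\ga\ra M_\ga$ be the map from the moduli stack to the projective moduli scheme. The \emph{BPS sheaf} and \emph{BPS cohomology} are
\[
\cB=\pH^1(p_*\vp),\qquad \fn_\ga=H^*(M_\ga,\cB[-1]),\qquad \fn=\textstyle\bigoplus_{\ga\in\Gamma}\fn_\ga .
\]

The Cartan subalgebra will be
\[
\fh=\fh^0\op\fh^1\op\fh^2=\Lambda^*\op H^3(X)\op\Lambda .
\]
Let $\cE$ be the universal sheaf. Define linear maps $\ka:\fh^i\ra H^i(\fM_\ga)$ by
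\[
\ka(\xi)=\xi(\ga),\qquad \ka(\eta)=\textstyle\int_X\ch_2(\cE)\cup\eta,\qquad \ka(\ch E)=c_1(\RHom(E,\cE)).
\]
By Riemann--Roch and Serre duality, on $\fM_\ga\times\fM_{\ga'}$ we have
\begin{equation}
r:=c_1(\RHom(\cE_1,\cE_2))=(\ka\ot\ka)(\Omega).
\label{eqr}
\end{equation}
Here $\Omega\in\fh\ot\fh$ is nondegenerate and supersymmetric. Its inverse is the evaluation pairing between $\fh^0$ and $\fh^2$, and up to sign the intersection form on $\fh^1$.

\begin{thm}
\label{thmA}
Let $\cA$ be a sector. The Hall product and Verdier duality can be normalized so that $\fn$ is a Lie superalgebra under the commutator, there are perfect Poincar\'e pairings $\fn_\ga^i\times\fn_\ga^{2-i}\ra\C$, and the following holds. Let $\fn_\pm=\bigoplus_\ga\fg_{\pm\ga}$ be two copies of $\fn$. Then
\[
\fg=\fn_-\op\fh\op\fn_+
\]
has a unique structure of Lie superalgebra, graded by charge and by cohomological degree, such that:
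\begin{itemize}
\item[{\bf(a)}] $\fn_+$ and $\fn_-$ are subalgebras, each with the Hall bracket.
\item[{\bf(b)}] $\fh$ is abelian, and $h\in\fh$ acts on $\fn_\pm$ by cup product with $\pm\ka(h)$.
\item[{\bf(c)}] The nondegenerate supersymmetric form $(\,,\,)$ given by $\Omega^{-1}$ on $\fh$ and by the Poincar\'e pairings on $\fg_\ga\times\fg_{-\ga}$ is invariant.
\end{itemize}
\end{thm}

Invariance determines the mixed brackets. The content of the theorem is the Jacobi identity, which amounts to a quadratic relation between the Hall bracket and its own transpose, Theorem \ref{thmcross} below.

Our main result concerns the sector of one-dimensional sheaves with $\chi(E)=0$. This sector does not depend on the polarization. Its charges are curve classes $\beta$, and $\fh=H^2(X)\op H^3(X)\op H^4(X)$.

\begin{thm}
\label{thmB}
Let $X$ be any simply connected smooth projective Calabi--Yau $3$-fold, and $\cA$ the sector of one-dimensional sheaves with $\chi(E)=0$. Then
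\[
\fg=\fz\op\fg_X,
\]
where the centre $\fz$ is a sub-Hodge structure of $H^3(X)$, and $\fg_X$ is an infinite-dimensional simple Lie superalgebra containing all the root spaces $\fg_{\pm\beta}$.
\end{thm}

The superdimension of $\fg_{\pm\beta}$ is $-\chi(M_\beta,\cB)$. By Toda \cite{Toda2}, \cite[Th.~6.4]{Toda1} and Pardon \cite{Par}, this is minus the genus zero Gopakumar--Vafa invariant. We do not use this fact. It shows, for example, that a quintic 3-fold gives a simple Lie superalgebra whose root spaces have superdimensions $-2875,-609250,\ldots.$

The negative half also gives information about the positive half. For $\ga\in\Gamma\subset\fh^2$, write $L$ for cup product with $\ka(\ga)$ on $\fn_\ga$.

\begin{thm}
\label{thmC}
Let $\cA$ be a sector and $\ga\in\Gamma$.
\begin{itemize}
\item[{\bf(a)}] If $L^2\ne0$, then $\fn_{k\ga}\ne0$ for all $k\ge1$.
\item[{\bf(b)}] If $L^{2q-1}\ne0$, then $\fn_\ga$ contains $q$ elements which generate a free Lie superalgebra. So if $L^3\ne0$, then $\dim\fn_{k\ga}$ grows at least exponentially in $k$.
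\end{itemize}
We have $L^j\ne0$ whenever $M_\ga$ has a smooth, simply connected connected component $Z$ consisting of stable sheaves, with $c_1(Z)^j\ne0$.
\end{thm}

The algebra $\fg$ is not literally a generalized Kac--Moody algebra, since its form has nonzero degree and $\fh^1\op\fh^2$ acts nilpotently. We do not treat charges with nonzero Euler pairing or with different reduced Hilbert polynomials, nor the comparison with heterotic strings proposed in \cite{HM2}.

The proofs borrow several ideas. The coproduct in \S\ref{s3} is modelled on those of Davison \cite{Dav} and Jindal, Kaubrys and Latyntsev \cite{JKL} for quivers. Its behaviour on BPS classes is related to work of Jindal and Negu\c t \cite{JN}. The description of the pairing by residues follows Kiem \cite{Kiem} and Jeffrey, Kiem, Kirwan and Woolf \cite{JKKW} for intersection cohomology. In \S\ref{s5} we use an argument of Atiyah and Bott \cite{AB}, rigid Noether--Lefschetz surfaces as in Voisin \cite{Voi1,Voi2} and Gholampour, Sheshmani and Thomas \cite{GST}, and Hecke operators like those used for symplectic surfaces in \cite{DHKSV}.
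\medskip

\noindent{\bf Conventions and notation.} Throughout, $X$ is a simply connected smooth projective complex 3-fold with a trivialization of $K_X$. Sheaves and cohomology have coefficients in $\C$, and functors are derived. We write $\omega$ for dualizing complexes, $\bD$ for Verdier duality, and $e(\cdot)$ for Euler classes. Parity is cohomological degree modulo 2. The symbol $s$ denotes the exchange of two tensor factors, with the Koszul sign. We put $\fM=\coprod_\ga\fM_\ga$ and $\cH=\bigoplus_\ga H^*(\fM_\ga,\vp)$, including $\ga=0$.

\section{BPS cohomology and its Poincar\'e pairing}
\label{s2}

Section \ref{s21} recalls the properties of $\vp$ that we use. In \S\ref{s22} we write $\fM$ locally as a critical locus in a stack of Kronecker modules, and in \S\ref{s23} we construct the pairing.

\subsection{Perverse sheaves on the stack of coherent sheaves}
\label{s21}

For a regular function $f$ on a smooth scheme $U$, put $\phi_fK=(\Gamma_{\{{\rm Re}f\le0\}}K)|_{f^{-1}(0)}$. The functor $\phi_f$ is perverse t-exact, and commutes with smooth pullback and proper pushforward. External product gives the Thom--Sebastiani isomorphism, which is associative and commutative. Cup product of $\phi_f$ with $\phi_{-f}$, and the half-turn $\phi_f\cong\phi_{-f}$, give a perfect \emph{standard pairing} $\phi_fK\ot\phi_f\bD K\ra\omega$, compatible with these operations \cite{Mas}.

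Suppose $\Gm$ acts on $U$ through $\la$, preserving $f$. Let $U^\la$ be the fixed locus, $f^\la=f|_{U^\la}$, and $U^\pm$ the attracting and repelling loci, with maps $\gr:U^\pm\ra U^\la$ and $i_\pm:U^\pm\ra U$. As $f\circ i_\pm=f^\la\circ\gr$, we may pull back along $\gr$ and push forward along $i_\pm$. This gives the \emph{standard isomorphisms}
\begin{equation}
\phi_{f^\la}\C\longrightarrow \gr_*i_\pm^!\phi_f\C\,[2\mathop{\rm codim}U^\pm].
\label{eqstd}
\end{equation}

Let $\fC$ be the stack of coherent sheaves on $X$. It is a d-critical stack by \cite[Th.~3.18]{BBBJ}. We fix the orientation of \cite{JU}, which is compatible with direct sums. An \emph{atlas} will mean a smooth morphism $t:R\ra\fC$ from a scheme, not necessarily surjective. We write $\vp$ also for the unshifted pullback $t^*\vp$. If $R$ is closed in a smooth $U$ with ideal $I$, the d-critical structure is a section of $\cO_U/I^2$. A \emph{chart} is a pair $(U,f)$ such that $f$ represents this section and $\Crit(f)=R$.

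\begin{thm}[{\cite[Th.s 3.18, 4.8]{BBBJ}, \cite[Th.~6.9]{BBDJS}}]
\label{thmBBBJ}
The canonical bundle of $\fC$ is $K=\det\RHom(\cE,\cE)$. There are a perverse sheaf $\vp$ on $\fC$ and a perfect pairing $\si:\vp\ot\vp\ra\omega$ such that in each chart:
\begin{itemize}
\item[{\bf(a)}] $K_U^2\cong t^*K\ot K_{R/\fC}^2$ on $R^{\rm red}$.
\item[{\bf(b)}] Locally $\vp\cong\phi_f\C[\dim U-\dim t]$, canonically up to sign. For two charts $(U,f),(U,f')$, the resulting isomorphism $\phi_f\C\cong\phi_{f'}\C$ near $x$ is determined by a square root of the ratio of the Hessian determinants on $T_xU/T_xR$.
\item[{\bf(c)}] $\si$ is a locally constant multiple of the standard pairing.
\end{itemize}
The same holds for $\fC^k$, whose perverse sheaf is identified with $\vp^{\boxtimes k}$ by the Thom--Sebastiani isomorphism.
\end{thm}

Let $\fF_k$ be the stack of sheaves with a $k$-step filtration, with its maps $\gr:\fF_k\ra\fC^k$ and $\ev:\fF_k\ra\fC$. If an atlas factors through $[R/\Gm]$, then the components of $R^\la$ and $R^\pm$ are atlases for $\fC^k$ and $\fF_k$. An equivariant chart $(U,f)$ for $R$ gives a chart $(U^\la,f^\la)$ for $R^\la$.

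\begin{thm}[{Kinjo--Park--Safronov \cite[Th.~B]{KPS}, Descombes \cite{Des}}]
\label{thmKPS}
On each component of $\fC^k$ where the Euler forms between the factors vanish, there is an isomorphism $\zeta:\vp^{\boxtimes k}\ra\gr_*\ev^!\vp$. In every equivariant chart it is a locally constant multiple of \eqref{eqstd}.
\end{thm}

These multiples are well defined, since $\vp$ has full support. We are free to rescale $\zeta$ and $\si$ on each connected component, and will do so in \S\ref{s33}. Where $\ev$ is proper, the case $k=2$ gives the \emph{Hall product} $x*y=\ev_*\zeta(x\ot y)$.

We will build charts using the following criterion.

\begin{lem}
\label{lemHess}
Let an atlas $R$ be closed in a smooth $U$, and let $f$ represent the d-critical structure. Then $\Crit(f)=R$ near $x\in R$ if and only if the Hessian of $f$ is nondegenerate on $N_x=T_xU/T_xR$.
\end{lem}

\begin{proof}
We always have $R\subseteq\Crit(f)$, and necessity is clear. If the Hessian is nondegenerate, the derivatives of $f$ in the directions $N_x$ cut out a smooth $U'\supseteq R$ with $T_xU'=T_xR$. By \cite[Prop.~2.7]{Joy}, any representative of the d-critical structure on such a minimal embedding is a chart near $x$. So $R\subseteq\Crit(f)\subseteq\Crit(f|_{U'})=R$.
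\end{proof}

\subsection{Quotient presentations and local charts}
\label{s22}

Fix a sector $\cA$. Each statement below involves finitely many charges, so we bound the multiplicities of our sheaves and choose $m\gg l\gg0$.

For a finite set $S$, let $R_S$ be the scheme of sheaves $E\in\cA$ with an isomorphism $\C^S\cong H^0(E(l))$. Let $G_S=\GL(\C^S)$, with diagonal torus $T_S$. Then $[R_S/G_S]$ is a finite, possibly empty, union of the $\fM_\ga$. Write $M_S,\cH_S,\fn_S$ for the corresponding union and sums.

The ratio $\nu=h^0(E(m))/h^0(E(l))$ is constant on $\cA$. Let $V_S$ be the semistable locus in the Grassmannian of $\nu|S|$-dimensional quotients of $\C^S\ot H^0(\cO_X(m-l))$, and $Y_S$ its GIT quotient. Then $R_S$ is closed in $V_S$ by \cite[Th.~4.3.3]{HL}, and $[V_S/G_S]$ is a stack of semistable Kronecker modules \cite{AK}. Its stable locus is dense, because the number of arrows is large. We often omit the subscript $S$.

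For $S=A\sqcup B$, let $\la=\la_A$ act with weight 1 on $\C^A$ and weight 0 on $\C^B$. Write $\gl^\pm$ for the parts of weight $\pm1$ in the Lie algebra of $G$. We have:
\begin{itemize}
\item[(i)] $V^\la=V_A\times V_B$ and $R^\la=R_A\times R_B$. As $V\ra Y$ is affine, $V^\pm$ are closed submanifolds of $V$, and $R^\pm=R\cap V^\pm$.
\item[(ii)] The normal bundle of $V^\la$ is $N^+\op N^-$, where $N^\pm$ have weights $\pm1$ and equal ranks. At each $T$-fixed point of the product of the two Grassmannians, $e(N^\pm)$ is a product of roots $\varepsilon_a-\varepsilon_b$ with $a\in A$, $b\in B$, up to sign.
\item[(iii)] The stabilizer in $T$ of a point of $V$ is generated by those $\la_A$ which fix it, since it is the group of units in an algebra of diagonal matrices.
\end{itemize}

\begin{lem}
\label{lemchart}
Each point of $M$ has an affine neighbourhood $Y^\circ\subset Y$ with a function $f$ whose pullback to the preimage $V^\circ\subset V$ is a chart for $R\cap V^\circ$.
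\end{lem}

\begin{proof}
As $V^\circ$ is affine and $G$ is reductive, the d-critical structure has an invariant representative $f$. Let $x\in R$ have closed orbit, so that it corresponds to $\bigoplus_iE_i\ot W_i$ with the $E_i$ stable and distinct. Its stabilizer is $\prod_i\GL(W_i)$, and $N_x=\bigoplus_{i,j}\Hom(W_i,W_j)^{a_{ij}}$. Here $a_{ij}$ is the difference between the dimensions of $\Ext^1$ for the Kronecker modules and for the sheaves.

Both dimensions are symmetric in $i,j$. For the modules, this holds because their dimension vectors are proportional. For the sheaves, it follows from Serre duality and $\chi(E_i,E_j)=0$. So $N_x$ has an invariant nondegenerate quadratic form. Adding an invariant element of $I^2$ to $f$, we can make this form the Hessian. Now apply Lemma \ref{lemHess} and shrink $Y^\circ$.
\end{proof}

We call these \emph{local charts}. As stabilizers are connected, the signs in Theorem \ref{thmBBBJ}(b) can be chosen consistently over a small analytic open set of $M$.

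Write $p$ also for $[V/G]\ra Y$. By \cite{MR} and \cite[\S4]{DM}, the complex $p_*\C[\dim V-\dim G]$ is a sum of shifted simple perverse sheaves in perverse degrees $\ge1$. Its first perverse cohomology is $\IC_Y$, and $p_*$ commutes with $\phi_f$. Hence $p_*\vp$ lies in perverse degrees $\ge1$, and $\cB=\phi_f\IC_Y$ in local charts. In particular there is a natural map $\fn\ra\cH$.

The classes $\ka(h)$ descend to $M$, and so act on $\fn$. Indeed, the stalk of $R^ip_*\C$ at $\bigoplus E_j\ot W_j$ is $H^i(\prod B\GL(W_j))$. This is zero for $i=1$, and for $i=2$ the image of $\ka(\ch E)$ is $\sum_j\chi(E,E_j)c_1(W_j)=0$.

\subsection{The pairing}
\label{s23}

Let $\sv=\sv_S$ be the product of the positive roots for some ordering of $S$. For a $T$-equivariant cohomology group $K$, write $K\sv^{-1}$ for its tensor product with the dual of the line $\C\sv$. The denominator is formal, since roots may be zero divisors. Put
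\[
\sH_S=H^*_T(R,\vp)\,\sv^{-1}.
\]
We have $H_T^*(R,\vp)=\cH_S\ot_{H^*(BG)}H^*(BT)$. So $x\mapsto(\sv x)\sv^{-1}$ identifies $\cH_S$ with the part of $\sH_S$ invariant under permutations of $S$.

The scalars act trivially on $R$ and $\vp$ is perverse, so $\vp$ descends to $[R/(G/\Gm)]$. Thus $p_*\vp$ is obtained from the pushforward from this stack by adjoining a polynomial variable of degree 2. Call a class \emph{basic} if it comes from $T/\Gm$-equivariant cohomology. Classes from $\fn$ are basic, as they lie in the lowest perverse degree.

Let $\mu=(\mu_T,\mu_\perp)$ be the moment map of the Grassmannian for ${\rm SU}(\C^S)$, split into its diagonal and off-diagonal parts. A neighbourhood of $\mu^{-1}(0)$ lies in $V$. The function $\an{\mu,\la_A}$ vanishes on $V^{\la_A}$ and is monotone along the flow. We choose the sign of $\mu$ so that
\begin{equation}
\pm\an{\mu,\la_A}\ge0\quad\text{on }V^\pm.
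\label{eqsign}
\end{equation}

Call a small value $\theta$ of $\mu_T$ \emph{generic} if it lies on no \emph{wall} $\an{\theta,\la_A}=0$ with $\emptyset\ne A\ne S$. By (iii), the compact form $T_c$ of $T/\Gm$ then acts freely on $\mu_T^{-1}(\theta)\cap V$. Let $\Theta$ be the pullback by $\mu_\perp$ of an equivariant Thom class with small support, oriented so that $\sv\Theta$ represents the product of all roots. For basic $\xi\in H_T^*(V)$ put
\[
\int_\theta\xi\,\sv^{-1}=\frac1{|S|!}\int_{\mu_T^{-1}(\theta)/T_c}\xi\,\Theta .
\]
This is Martin's formula \cite{Mar}. On $G$-equivariant classes supported over a compact subset of the stable locus, it is the usual integral over $Y$.

For basic $x\in\cH_S$ and $u\in\sH_S$, the product $\si(x\cup u)$ is a Borel--Moore class on $R$. Push it forward to $V$, and define
\[
\an{x,u}_\theta=\int_\theta\si(x\cup u).
\]

\begin{prop}
\label{proppair}
The induced pairing $\an{\,,\,}:\fn^i_\ga\times\fn_\ga^{2-i}\ra\C$ is perfect, and independent of $\theta,l,m$. In particular, $\fn\ra\cH$ is injective.
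\end{prop}

\begin{proof}
We may take $\theta$ rational and regular. Then $Y_\theta=\mu^{-1}(\theta)/T_c$ is a GIT quotient of the product of $V$ with the flag variety. It is smooth over $[V/(G/\Gm)]$ and projective over $Y$. Our integral is the integral over $Y_\theta$ against the Euler class of the flag directions, divided by $|S|!$.

So the pairing is built from smooth pullback, cup product and proper pushforward. It therefore comes from a morphism of perverse sheaves $\cB\ra\bD\cB$. In a local chart, this morphism is $\phi_f$ of the analogous morphism $\IC_Y\ra\bD\IC_Y$, times the constant in Theorem \ref{thmBBBJ}(c). The latter morphism is determined on the stable locus, where it is Poincar\'e duality. Hence $\cB\ra\bD\cB$ is an isomorphism, independent of $\theta$.

Another choice $l',m'$ uses flags in the bundle $H^0(\cE(l'))$ instead. After \'etale localization on $Y^\circ$, this bundle extends to $[V^\circ/G]$, by lifting an invariant idempotent. Near $M$, the relative GIT quotient of its flag bundle is again smooth and projective. So the same argument, in the same local chart, gives the same morphism.
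\end{proof}

\section{The Hall product and the exchange operator}
\label{s3}

In \S\ref{s31} we express the Hall product in torus-equivariant cohomology. The main result of this section, Proposition \ref{propR}, compares the two orders of multiplication. We use it in \S\ref{s33} to normalize $\zeta$ and $\si$.

\subsection{Abelianization}
\label{s31}

Let $S=A\sqcup B$. The isomorphism $\zeta$ identifies $H_T^*(R^\la,\vp\boxtimes\vp)$, up to a shift by $2|A||B|$, with the cohomology of $\vp$ with supports in $R^+$. Forgetting supports gives a map $j_+$ to $H^*_T(R,\vp)$. Using $R^-$ and $\zeta\circ s$ instead gives $j_-$. Define $J_{A,B}:\sH_A\ot\sH_B\ra\sH_S$ by
\[
J_{A,B}(x\sv_A^{-1}\ot y\sv_B^{-1})=j_+(x\ot y)\,\bigl(\sv_A\sv_B\,e(\gl^-)\bigr)^{-1}.
\]
The map $\ev$ is the closed embedding of $R^+$ followed by a Grassmann bundle. The usual formula for integration over a Grassmannian gives
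\begin{equation}
x*y=\textstyle\sum_{S=A\sqcup B}J_{A,B}(x\ot y)
\label{eqshuffle}
\end{equation}
for $x,y\in\cH$, where the sum is over decompositions of the appropriate sizes.

\emph{Localization at $A|B$} will mean inverting the roots $\varepsilon_a-\varepsilon_b$ for $a\in A$, $b\in B$. By (iii) and the localization theorem, it makes $j_\pm$ and restriction to $R^\la$ isomorphisms. By (ii), it makes $e(N^\pm)$ invertible. Explicitly, $j_\pm^{-1}$ is cup product with the Thom class of $V^\pm$, divided by $e(N^\mp)$.

Let $\tau_A^z:\sH_A\ra\sH_A[z]$ be the translation which fixes basic classes and sends $\varepsilon_a\mapsto\varepsilon_a+z$. It extends to the localization of $\sH_A\ot\sH_B$, with values in Laurent series in $z^{-1}$. We have $\tau_S^zJ_{A,B}=J_{A,B}\tau_A^z\tau_B^z$. Define
\[
\Delta_{A,B}(z)=\tau_A^zJ_{A,B}^{-1}:\sH_S\longrightarrow(\sH_A\ot\sH_B)((z^{-1})).
\]
Define the \emph{exchange operator} $\sR_{A,B}$ on the localization of $\sH_A\ot\sH_B$ by
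\begin{equation}
J_{A,B}=J_{B,A}\circ s\circ\sR_{A,B}.
\label{eqRdef}
\end{equation}

\subsection{The exchange operator to first order}
\label{s32}

Consider an equivariant chart $(U,f)$ whose normal bundle along $U^\la$ is $T_U^+\op T_U^-$, with weights $\pm1$. Let $\ep_\pm$ be the ratios of $\zeta$ and $\zeta\circ s$ to the two standard isomorphisms. Let $d$ be the rank of the weight one part of $T_U-T_{R/\fC}$.

\begin{prop}
\label{propR}
We have $\tau_A^z\sR_{A,B}=\sR(z)\tau_A^z$, where
\[
\sR(z)=\mathsf c\,\bigl(1+r\,z^{-1}+O(z^{-2})\bigr)
\]
with $r$ as in \eqref{eqr}, and $\mathsf c$ locally constant on $\fM\times\fM$. In any chart as above, $\mathsf c=(-1)^d\ep_+/\ep_-$.
\end{prop}

The class $r$ vanishes locally on $M\times M$, so this cannot be checked in local charts. We will use a smooth cover which has a global chart and loses no information in degree two.

\begin{proof}
\emph{Step 1: the formula in a chart.} Restricted to $R^\la$, the maps $j_\pm$ come from morphisms $\iota_\pm:\vp\boxtimes\vp\ra\vp|_{R^\la}[2|A||B|]$. The Thom classes of $V^\pm$ invert these after localization. So $\sR=(-1)^{|A||B|}\iota_-^{-1}\iota_+$ lies in the localization of $\Ext_T^*(\vp\boxtimes\vp,\vp\boxtimes\vp)$. Its translate is $\sR(z)=\sum_i\sR_iz^{-i}$ with $\sR_i\in\Ext_T^{2i}$, and $\sR_i=0$ for $i<0$ by perversity.

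In a chart, the composite of $\iota_\pm$ with the restriction map $(\phi_f\C)|_{U^\la}\ra\phi_{f^\la}\C$ is $\ep_\pm e(T_U^\mp)$, by the self-intersection formula. Therefore
\begin{equation}
\begin{split}
\sR(z)&=(-1)^{|A||B|}\,\frac{\ep_+}{\ep_-}\,\frac{\tau_A^ze(T_U^-)}{\tau_A^ze(T_U^+)}\\
&=(-1)^d\,\frac{\ep_+}{\ep_-}\,\bigl(1-c_1(T_U^+\op T_U^-)z^{-1}+\cdots\bigr).
\end{split}
\label{eqRchart}
\end{equation}
Apply Theorem \ref{thmBBBJ}(a) to $U$ and to $U^\la$, and use $c_1(\gl^+\op\gl^-)=0$. This gives
\[
-2c_1(T_U^+\op T_U^-)=c_1(\op^*K)-c_1(K\boxtimes K)=2r.
\]
So the proposition holds on each chart. This determines $\sR_0=\mathsf c$ globally, since morphisms of perverse sheaves form a sheaf.
\smallskip

\emph{Step 2: a cover with a global chart.} By Jouanolou's trick there is an affine space bundle over $Y$ whose total space is affine. Pulling back along it does not change Ext groups, so we may assume that $V$ is affine. Choose an invariant representative $f$ of the d-critical structure. Choose an equivariant map $\psi:V\ra W$ to a representation, with zero scheme $R$.

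Let $F=F_0\op F_1\op F_{-1}$ be a sum of three characters of $T$, where $\la$ has weight $i$ on $F_i$. Let an auxiliary torus $\Gm^2$ scale $F_0$ and $F_1$. Let $Q$ be the space of $\la$-invariant quadratic forms on $W\op F$. The function
\[
f'(v,q,w)=f(v)+q(\psi(v),w)\qquad\text{on }V\times Q\times F
\]
is $T\times\Gm^2$-invariant, and represents the d-critical structure of $R\times Q$. Let $R'\subset R\times Q$ be the open set near which $\Crit(f')=R\times Q$. Then $R'$ has a global equivariant chart.

As $\la$ acts trivially on $Q$, the morphisms $\iota_\pm$ for $R'$ are the pullbacks of those for $R$. So Step 1 gives $\pi^*\sR_1=\mathsf c\,\pi^*r$, where
\[
\pi:[R'^\la/T\times\Gm^2]\longrightarrow[R^\la/T].
\]

\emph{Step 3: $\pi^*$ is injective on $\Ext^2$.} Let $x=(E_1,E_2)\in R^\la$. By Serre duality, the parts of weights $1$ and $-1$ in $T_xR$ differ in dimension by $\pm\chi(E_1,E_2)=0$. With (ii), this shows that $N_x\op F$ has weights $0,1,-1$ with multiplicities $a,b,b$, for some $a,b\ge1$.

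The map ${\rm d}\psi:N_x\ra W$ is injective. So taking the Hessian of $f'$ is an affine surjection from $Q$ to the $\la$-invariant quadratic forms on $N_x\op F$. By Lemma \ref{lemHess}, the fibre of $R'^\la$ over $x$ is homotopy equivalent to $\GL(a)/{\rm O}(a)\times\GL(b)$. It is connected, and its $H^1$ is spanned by the two determinants. The torus $\Gm^2$ scales these by independent characters. Hence the fibres of $\pi$ are connected and have $H^1=0$.

As $\pi$ is smooth, the fibre $K'$ of the trace map $\pi_!\pi^!\C\ra\C$ thus lies in degrees $\le-2$. For a perverse sheaf $\mathcal P$, the kernel of $\pi^*$ on $\Ext^2(\mathcal P,\mathcal P)$ is a quotient of $\Ext^1(\mathcal P\ot K',\mathcal P)$. This vanishes, since $\mathcal P\ot K'$ lies in perverse degrees $\le-2$. So $\sR_1=\mathsf c\,r$.
\end{proof}

\subsection{Normalizations}
\label{s33}

Coherence conditions on $\zeta$ are hypotheses in \cite{KPS,BDIKP}. We show that in a sector they can be arranged.

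As $R^-\cap R^+=R^\la$, the cup product of classes supported on $R^-$ and $R^+$ is supported on $R^\la$. Through $\zeta$ and $\si$, this gives a second pairing on $\vp\boxtimes\vp$.

\begin{prop}
\label{propnorm}
We can rescale $\zeta$ and $\si$ so that $\zeta$ is associative, $\mathsf c=1$, and this second pairing is $\si\boxtimes\si$. The resulting Hall algebra is unique up to isomorphism.
\end{prop}

\begin{proof}
Let $P=\pi_0(\fM)$, a commutative monoid. For $a,b,c\in P$, the two composites of $\zeta$ for three-step filtrations are both multiples of the standard isomorphism in charts. Let $\mathsf a(a,b,c)\in\C^*$ be their ratio. It satisfies the pentagon identity.

In a chart, $U^+$ and $U^-$ meet transversally in $U^\la$. So the standard isomorphisms carry the standard pairing on $U$ to that on $U^\la$. Hence the second pairing is $\mathsf e(a,b)\,\si\boxtimes\si$, where $\mathsf e$ is $\ep_+\ep_-$ times the ratio of the constants in Theorem \ref{thmBBBJ}(c) for $U$ and $U^\la$. In particular $\mathsf e$ is symmetric.

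Neither $\mathsf c$ nor $\mathsf e$ depends on $l,m$. Indeed, the same definitions apply to the fibre product of two presentations over $\fM$, and the formulae in charts are unchanged by smooth pullback.

Next take a chart near a sum of three sheaves. Each ordering and bracketing of the summands gives a composite of two maps $\zeta$, which is $\ep$ times the standard isomorphism. Multiply $\ep$ by $(-1)^d$ for each inverted pair of summands, where $d$ is the rank attached to that pair. By Proposition \ref{propR}, a change of bracketing changes this number by $\mathsf a$, and an exchange changes it by $\mathsf c$. So $\mathsf a,\mathsf c$ satisfy the hexagon identities. Also $\mathsf c(a,b)\mathsf c(b,a)=1$.

We claim that $\mathsf c(a,a)=1$. Take $|A|=|B|$, a point $(x,x)\in R^\la$, and a local chart $(V^\circ,f)$ around it. Let $w\in G$ exchange $A$ and $B$. It lies in the connected stabilizer of $(x,x)$, so it respects the isomorphism of Theorem \ref{thmBBBJ}(b) there. It exchanges $\zeta$ with $\zeta\circ s$, and exchanges the two standard isomorphisms. So $\ep_+/\ep_-$ is the ratio of two actions of $w$ on
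\[
\vp\boxtimes\vp\cong\phi_{f^\la}\C[2D],\qquad D=\dim V_A-\dim G_A,
\]
namely the symmetry $s$ and the geometric action.

If $f^\la$ has the form $f_A\boxplus f_A$, this ratio is the Koszul sign $(-1)^D$. In general, both $f^\la$ and $f_A\boxplus f_A$ are $w$-invariant charts on $V_A\times V_A$ near $(x,x)$. The isomorphism between their vanishing cycles is $w$-equivariant, because $w$ fixes the square root in Theorem \ref{thmBBBJ}(b). So the ratio is always $(-1)^D$. Here $d=D$, which proves the claim.

Thus $\mathsf a,\mathsf c$ make $P\times B\C^*$ a symmetric monoidal groupoid. Its group completion is a strictly commutative Picard groupoid with $\pi_1=\C^*$. By \cite[\S1.4]{Del} this comes from a two-term complex of abelian groups, and so it splits. A splitting gives a rescaling of $\zeta$ with $\mathsf a=\mathsf c=1$.

Once $\mathsf a=1$, the formula for $\mathsf e$ shows that it is a 2-cocycle. A symmetric 2-cocycle on $P$ with values in $\C^*$ is a coboundary, because it defines an abelian extension of the group completion of $P$ by a divisible group. So we can rescale $\si$ to make $\mathsf e=1$. The same fact gives uniqueness.
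\end{proof}

We use these normalizations from now on. Then the maps $J$ and the Hall product are associative.

\section{The algebra of BPS states}
\label{s4}

In \S\ref{s41} we define a bracket and a cobracket on $\fn$. Theorem \ref{thmcross} in \S\ref{s42} says that they are compatible and are transposes of each other. We prove it in \S\ref{s43}, and deduce Theorem \ref{thmA} in \S\ref{s44}.

\subsection{The bracket and the cobracket}
\label{s41}

Part (a) of the next lemma is the analogue of \cite[Cor.~6.11]{DM}; see also \cite{BDIKP}.

\begin{lem}
\label{lemorder}
{\bf(a)} The subspace $\fn\subset\cH$ is closed under the supercommutator.

\noindent{\bf(b)} Let $x\in\fn_S$ and $S=A\sqcup B$ with $A,B\ne\emptyset$. Then
\[
\Delta_{A,B}(z)x=\de_{A,B}(x)z^{-1}+O(z^{-2}),\qquad\text{with }\de_{A,B}(x)\in\fn_A\ot\fn_B.
\]
\end{lem}

\begin{proof}
The direct sum map $\op:Y_A\times Y_B\ra Y_S$ is finite, so $\op_*$ is perverse t-exact.

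(a) The commutator comes from a morphism $\op_*(\cB\boxtimes\cB)[-2]\ra p_*\vp$. This factors through $\cB[-1]$ if it vanishes on $\pH^2$, which is a local condition. Let $m_\pm$ be the two Hall products for the constant sheaf on $[V/G]$. As $\mathsf c=1$, in a local chart our morphism is a multiple of $\phi_f(m_+-(-1)^dm_-)$.

Every simple summand of $\op_*(\IC\boxtimes\IC)$ has support equal to the image of $\op$. So it is enough to check that $m_+-(-1)^dm_-$ vanishes on the stalk at a sum of two distinct stable modules. The normal slice there is $\C^d\op\C^d$, with weights $\pm u$. The maps $m_\pm$ send 1 to $(\mp u)^d$, as required.

(b) On $\cH_S$, the map $J_{A,B}^{-1}$ is cup product with the Thom class of $V^+$, multiplied by $e(\gl^-)/e(N^-)$. So the coefficient of $z^{-i}$ comes from a morphism
\[
\cB[-1]\longrightarrow\op_*(p_*\vp\boxtimes p_*\vp)[2i].
\]
The target lies in perverse degrees $\ge2-2i$. Hence the morphism is zero for $i\le0$.

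For $i=1$, it factors through the lowest perverse cohomology $\op_*(\cB\boxtimes\cB)$, provided it vanishes on $\pH^1$. In a local chart, the map on $\pH^1$ is $\phi_f$ of a map from $\IC_Y$ to a perverse sheaf supported on the strictly semistable locus. Any such map is zero.
\end{proof}

Summing $\de_{A,B}$ over the sizes of $A$ and $B$ gives a map $\de:\fn\ra\fn\ot\fn$ of degree 2.

\subsection{The main result}
\label{s42}

Write $x\cdot{}$ for the adjoint action of $x$ on $\fn\ot\fn$.

\begin{thm}
\label{thmcross}
After multiplying $\an{\,,\,}$ by a universal sign, we have
\begin{align}
\de[x,y]&=x\cdot\de y-(-1)^{|x||y|}\,y\cdot\de x+(1-s)\bigl(r\cup(x\ot y)\bigr),
\label{eqcocycle}\\
\an{x,[y,y']}&=\an{\de x,y\ot y'}
\label{eqadjoint}
\end{align}
for all homogeneous $x,y,y'\in\fn$.
\end{thm}

By \eqref{eqadjoint} and Proposition \ref{proppair}, $\de$ is the transpose of the bracket. In particular it does not depend on $l,m$.

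\subsection{Proof of Theorem \ref{thmcross}}
\label{s43}

Take two decompositions $S=A\sqcup B=A'\sqcup B'$ into nonempty sets. Label the sets $A\cap A'$, $A\cap B'$, $B\cap A'$, $B\cap B'$ by $1,2,3,4$. After localization at $A'|B'$, associativity and \eqref{eqRdef} give
\[
J_{A,B}(J_{1,2}\ot J_{3,4})=J_{A',B'}(J_{1,3}\ot J_{2,4})\,s_{23}\,\sR_{2,3},
\]
and $J_{1,2}$, $J_{3,4}$, $J_{A',B'}$ are invertible. Now apply $\tau^z_{A'}$. Since $\sR_{2,3}$ commutes with simultaneous translation of its two factors, we obtain
\begin{equation}
\Delta_{A',B'}(z)J_{A,B}=(J_{1,3}\ot J_{2,4})\,s_{23}\,\sR_{2,3}(-z)\,\bigl(\Delta_{1,2}(z)\ot\Delta_{3,4}(z)\bigr).
\label{eqMackey}
\end{equation}

Evaluate this on $x\ot y\in\fn_A\ot\fn_B$. By Lemma \ref{lemorder}(b) and Proposition \ref{propR}, there are four cases.
\begin{itemize}
\item[(1)] If $A'=A$, the result is $x\ot y$.
\item[(2)] If $A'=B$, it is $s(1-rz^{-1})(x\ot y)+O(z^{-2})$.
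\item[(3)] If $A'|B'$ splits exactly one of $A,B$, it is $O(z^{-1})$. The coefficient of $z^{-1}$ is obtained by applying $\de$ to that factor and then multiplying.
\item[(4)] If $A'|B'$ splits both, it is $O(z^{-2})$.
\end{itemize}
Sum over $A$, using \eqref{eqshuffle}. The coefficient of $z^{-1}$ in $\Delta(z)(x*y)$ is
\[
(x\ot1+1\ot x)*\de y+\de x*(y\ot1+1\ot y)-s\bigl(r\cup(x\ot y)\bigr).
\]
As $r$ commutes with $s$, antisymmetrizing in $x,y$ gives \eqref{eqcocycle}.
\smallskip

For \eqref{eqadjoint} we vary $\theta$. Let $\theta_\pm$ lie on the two sides of the wall for $A|B$, near a general point $(\theta_A,\theta_B)$ of it. Take $\sv=\sv_A\sv_Be(\gl^-)$. Then $\Theta$ restricts on $V^\la$ to $\Theta_A\Theta_Be(\gl^+)$. The wall-crossing formula of Guillemin and Kalkman \cite{GK} says that $\int_\theta\xi\sv^{-1}$ jumps by
\begin{equation}
\eta\binom{|S|}{|A|}^{-1}\int_{\theta_A}\int_{\theta_B}\Res_z\tau_A^z\Bigl(\frac{\xi|_{V^\la}\,e(\gl^+)}{e(N^+)e(N^-)}\Bigr)\sv_A^{-1}\sv_B^{-1},
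\label{eqGK}
\end{equation}
where $\eta$ is a universal sign and $\Res_z$ is the coefficient of $z^{-1}$.

Let $x\in\fn_S$, and let $u\in\sH_S$ be basic. After localization, write $x=j_-(x')/e(\gl^+)$ and $u=J_{A,B}(u')$. By Proposition \ref{propnorm}, the class $e(\gl^+)\,\si(x\cup u)$ is the pushforward from $R^\la$ of $(\si\boxtimes\si)(x'\cup u')$. So the Euler classes in \eqref{eqGK} cancel. Also
\[
\tau_A^zx'=\sR(z)\Delta_{A,B}(z)x=\de_{A,B}(x)z^{-1}+O(z^{-2}).
\]
We conclude that if $\Delta_{A,B}(z)u=u_0+O(z^{-1})$ with $u_0\in\fn_A\ot\fn_B$, then $\an{x,u}_\theta$ jumps across this wall by
\begin{equation}
\eta\binom{|S|}{|A|}^{-1}\an{\de_{A,B}x,u_0}.
\label{eqjump}
\end{equation}

Now let $y\in\fn_A$ and $y'\in\fn_B$. Put $u_+=J_{A,B}(y\ot y')$ and $u_-=J_{B,A}s(y\ot y')$. By cases (3) and (4), $\an{x,u_\pm}_\theta$ does not jump across any wall other than that for $A|B$. By cases (1) and (2), across that wall both functions jump by the number $c$ given by \eqref{eqjump} with $u_0=y\ot y'$.

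The class $u_\pm$ is supported on $R^\pm$. So by \eqref{eqsign}, $\an{x,u_\pm}_\theta=0$ when $\pm\an{\theta,\la_A}<0$. It follows that $\an{x,u_+-u_-}_\theta=c$ for every generic $\theta$.

Summing over the $\binom{|S|}{|A|}$ choices of $A$ gives $\an{x,[y,y']}=\eta\an{\de x,y\ot y'}$. Replacing $\an{\,,\,}$ by $\eta\an{\,,\,}$ gives \eqref{eqadjoint}. \qed

\subsection{Proof of Theorem \ref{thmA}}
\label{s44}

The classes $\ka(h)$ are additive in short exact sequences. So $\fh$ acts on $\fn$ by commuting derivations, by the projection formula. Let $\fb=\fh\ltimes\fn$. Cup products are self-adjoint for $\an{\,,\,}$. So \eqref{eqadjoint} shows that $\de$ is an $\fh$-equivariant Lie cobracket.

Define $\de_\fb:\fb\ra\fb\ot\fb$ to be zero on $\fh$, and
\[
\de_\fb(x)=\de x+\tfrac12(1-s)[\Omega,x\ot1]\qquad\text{for }x\in\fn .
\]
Its transpose is the bracket of a semidirect product $\fh^*\ltimes\fn^*$, so it is a Lie cobracket.

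We claim that $\de_\fb$ is a 1-cocycle. If one argument lies in $\fh$, the cocycle identity is $\fh$-equivariance. Suppose both arguments $x,y$ lie in $\fn$. The components of the identity in $\fh\ot\fn$ and $\fn\ot\fh$ say that $\fh$ acts by derivations. By \eqref{eqr}, the terms involving $\Omega$ contribute $(1-s)(r\cup(x\ot y))$ to the component in $\fn\ot\fn$. So that component is \eqref{eqcocycle}.

Thus $\fb$ is a Lie superbialgebra, with cobracket of degree 2. Its weight spaces are finite-dimensional, and each charge has finitely many decompositions. So it has a Drinfeld double $\fb\op\fb^*[-2]$ as in \cite{Dri}, where $\fb^*$ is the graded dual. The shift is even and introduces no signs.

Regard $\Omega$ as a map $\fh^*\ra\fh$. In the double, $\xi\in\fh^*$ acts as $\frac12\Omega\xi$. So the elements $\xi-\frac12\Omega\xi$ form a central subspace, on which the invariant form is nondegenerate. Let $\fg$ be its orthogonal complement. It is spanned by $\fn$, by $\fn^*[-2]$, and by the elements $\xi+\frac12\Omega\xi$. Identifying such an element with $\Omega\xi$ gives a copy of $\fh$, with its given action and the form $\Omega^{-1}$.

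By \eqref{eqadjoint}, the map $y\mapsto\an{\,\cdot\,,y}$ is an isomorphism of graded Lie superalgebras $\fn\ra\fn^*[-2]$. Under it, the coadjoint action of $h$ becomes $-\ka(h)$. This proves (a)--(c). Uniqueness holds because invariance determines the pairing of $[\fn_+,\fn_-]$ with each of $\fn_+,\fn_-,\fh$. \qed

\section{Simplicity and towers of BPS states}
\label{s5}

Simplicity rests on a non-vanishing result, Proposition \ref{propnonzero}. The difficulty is that a smooth open part of $M_\beta$ need not contribute to the global cohomology of $\cB$, and we know nothing about the singularities elsewhere. In \S\ref{s51} we show that classes extend from the semistable locus to all pure sheaves. In \S\ref{s52} we find complete unobstructed families of curves. In \S\ref{s53} we apply Hecke operators to such a family, to produce a global fundamental class for its Jacobians. Sections \ref{s54} and \ref{s55} prove Theorems \ref{thmB} and \ref{thmC}.

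\subsection{Extending classes from the semistable locus}
\label{s51}

The next lemma adapts the argument of Atiyah and Bott \cite{AB}.

\begin{lem}
\label{lemHN}
Let $\fC'$ be the stack of pure one-dimensional sheaves with given Chern character, and $\fC'^{\rm ss}$ its semistable locus for some polarization. Then $H^*(\fC',\vp)\ra H^*(\fC'^{\rm ss},\vp)$ is surjective.
\end{lem}

\begin{proof}
Add the Harder--Narasimhan strata one at a time. Let $[R/G]$ be a finite type open substack, presented by a Quot scheme, in which a stratum $i:R_1\hookrightarrow R$ is closed. It is enough to show that $H^*_G(R_1,i^!\vp)\ra H^*_G(R,\vp)$ is injective.

The stratum is the open substack of some $\fF_k$ on which the graded pieces are semistable. These graded sheaves are parametrized by an open set $Z\subset R^\la$, for a cocharacter $\la$. By Theorem \ref{thmKPS}, restriction embeds $H_G^*(R_1,i^!\vp)$ in
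\[
H_T^*(Z,(i^!\vp)|_Z)\cong H_T^*(Z,\vp^{\boxtimes k}).
\]
As $\la$ acts trivially on $Z$ and $\vp^{\boxtimes k}$ is perverse up to shift, this group has the form $H^*_{T/\la}(Z,\vp^{\boxtimes k})[z]$. So characters nontrivial on $\la$ act injectively on it.

Let $R''=R\setminus(R^\la\setminus Z)$. Then $\la$ has no fixed points on $R''\setminus R_1$. So $H^*_T(R''\cap R_1,i^!\vp)\ra H^*_T(R'',\vp)$ becomes an isomorphism when those characters are inverted. A class in our kernel therefore restricts to a torsion class on $Z$, and so is zero.
\end{proof}

\subsection{Rigid linear systems}
\label{s52}

We use Voisin's theorem that Noether--Lefschetz loci in $X$ have reduced isolated points.

\begin{thm}[Voisin \cite{Voi1,Voi2}]
\label{thmVoisin}
Every ample class on $X$ has a multiple $H$ with the following property. There are a smooth surface $\Sigma\in|H|$ and a line bundle $\cL$ on $\Sigma$, such that $c_1(\cL)$ pushes forward to zero in $H^4(X)$, and $\cL$ extends to no nontrivial first order deformation of $\Sigma$ in $X$.
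\end{thm}

Take $k$ odd and large, and let $\bP=|\cL^2(kH)|$, a linear system on $\Sigma$. Its members $C$ have class $\beta=kH^2$ in $X$. Let $g$ be their arithmetic genus. Put $\cN=\cL(\frac{k+1}2H)$, so that $\cN^2=K_\Sigma(C)$.

\begin{lem}
\label{lemrigid}
Line bundles on members of $\bP$ form a smooth open substack of $\fC$. For every $C\in\bP$, the sheaves $\cO_C(-H)$ and $\cN|_C$ are $H$-stable, and $\chi(\cN|_C)=0$.
\end{lem}

\begin{proof}
For large $k$, the map $H^0(\cO_\Sigma(H))\ra H^0(\cO_C(H))$ is bijective. So a first order deformation of $C$ in $X$ is a Cartier divisor in a first order deformation of $\Sigma$. The latter is trivial by Theorem \ref{thmVoisin}. As $H^1(\cO_\Sigma)=0$, it follows that $\bP$ is open in the Hilbert scheme of $X$.

Locally cyclic sheaves form an open substack of $\fC$, and a flat family of them is a line bundle on a flat family of subschemes. Line bundles on curves are unobstructed. This proves the first claim.

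The proper pure quotients of a line bundle on $C$ are its restrictions to divisors $0<C'<C$. We compute intersection numbers on $\Sigma$. The slope of $\cO_{C'}$ is $-\frac12(C'^2/HC'+1)$. For $k>-4\cL^2$, the Hodge index theorem gives
\[
\frac{C'^2}{HC'}\le\frac{HC'}{H^2}\le k-\frac1{H^2}<k+\frac{4\cL^2}{kH^2}=\frac{C^2}{HC}.
\]
So $\cO_C$ is stable, and hence so is $\cO_C(-H)$. Finally, $\chi(\cN|_{C'})=\frac12C'(C-C')$. This is zero for $C'=C$. It is positive for $0<C'<C$, because ample divisors are numerically connected.
\end{proof}

So $C\mapsto\cN|_C$ embeds $\bP$ in the smooth stable locus of $M_\beta$. There $\cB$ is a shifted local system of rank one, which is trivial along $\bP$. Hence linear subspaces of $\bP$ have classes $[\bP^j]\in\fn_\beta$.

Let $h$ be the hyperplane class of $\bP$. The universal curve in $\bP\times X$ has class $h\ot H+1\ot\beta$. So for $a\in\fh^2=H^4(X)$ we have
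\begin{equation}
\ka(a)\cup[\bP^j]=(H\cdot a)\,[\bP^{j-1}].
\label{eqincidence}
\end{equation}

\subsection{Non-vanishing}
\label{s53}

\begin{prop}
\label{propnonzero}
The point class $[\bP^0]$ is nonzero in $\fn_\beta$.
\end{prop}

\begin{proof}
Let $\fC_n$ be the stack of pure sheaves of class $\beta$ with $\chi=n+1-g$. Let $\fP_n\subset\fC_n$ be the open substack of line bundles of degree $n$ on smooth members of $\bP$. On $\fP_n$, the sheaf $\vp$ is a shifted local system of rank one.

The stack of sheaves of length one is $X\times B\Gm$, where $\vp=\C[2]$ because $X$ is simply connected. Consider inclusions $E'\subset E$ of pure sheaves with quotient of length one. The map $\ev$ remembering $E$ is proper. So the Hall product with $\alpha\in H^*(X)$ gives a Hecke operator
\[
\mathsf T_\alpha:H^*(\fC_n,\vp)\longrightarrow H^*(\fC_{n+1},\vp).
\]

Over $\fP_{n+1}$, the map $\ev$ is the universal curve, and $E'=E(-x)$ lies in $\fP_n$. There the morphism $\gr^*(\vp\boxtimes\vp)\ra\ev^!\vp$ adjoint to $\zeta$ is a map between rank one local systems in the same degree. We claim it is an isomorphism.

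Take a minimal equivariant atlas $R$ and a minimal equivariant chart $(U,f)$ at $E'\op\cO_x$, with $x\in C$. We have $\dim\Ext^1(\cO_x,E')=1$ and $\dim\Ext^1(E',\cO_x)=2$. So $U$ has one coordinate $a$ of weight 1 and two coordinates $b_1,b_2$ of weight $-1$. As $R^\la$ is smooth, $f^\la=0$. Hence $f=a(b_1g_1+b_2g_2)$ for invariant functions $g_1,g_2$.

Inside $U^+=\{b=0\}$, the scheme $R^+$ is cut out by $ag_1$ and $ag_2$. Its open part $a\ne0$ parametrizes nonsplit extensions, so it is smooth over the universal curve, and has codimension two in $U^+$. Therefore $ag_1,ag_2,b_1,b_2$ are part of a coordinate system there. In these coordinates $f$ is a nondegenerate quadratic form in four variables, and $U^+$ is a maximal isotropic subspace. The class of such a subspace generates the vanishing cycles, which proves the claim.

It follows that on the Picard variety of a smooth $C\in\bP$, the operator $\mathsf T_\alpha$ is a nonzero multiple of convolution with $\alpha|_C$ along $C\times\Pic^n(C)\ra\Pic^{n+1}(C)$, with local coefficients.

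Put $n_0=-H\cdot C$. By Lemma \ref{lemrigid}, the sheaves $\cO_C(-H)$ form a closed, simply connected smooth substack of $\fC_{n_0}^{\rm ss}$, contained in its smooth locus. By Lemma \ref{lemHN}, its class extends to some $y\in H^*(\fC_{n_0},\vp)$. The restriction of $y$ to $\Pic^{n_0}(C)$ is the class of a point.

The map $C^g\ra\Pic^{n_0+g}(C)$ has degree $g!$ and is surjective on fundamental groups. So the local system on $\Pic^{n_0+g}(C)$ is trivial, and $\mathsf T_1^gy$ restricts to a nonzero section of it. As $H\cdot C\ne0$, the operator $\mathsf T_H$ takes nonzero sections to nonzero sections. Therefore
\[
x=\mathsf T_H^{\,H\cdot C-1}\,\mathsf T_1^g\,y\in H^*(\fC_{g-1},\vp)
\]
restricts to a nonzero section of the local system on $\fP_{g-1}$.

Restrict $x$ to $\fM_\beta$, and represent $[\bP^0]$ by a point of $\fP_{g-1}$. Then $\si(x\cup[\bP^0])$ is a nonzero multiple of the class of a stable orbit in $V$. The integral $\int_\theta$ of that class is 1. Hence $[\bP^0]\ne0$.
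\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
\label{s54}

As $H^{2,0}(X)=0$, ample classes span $H^2(X)$. By the hard Lefschetz theorem their squares span $H^4(X)$. So Proposition \ref{propnonzero} shows that there are infinitely many roots, and that they span $\Lambda=H^4(X)$.

Let $\fz\subset H^3(X)$ be the subspace acting by zero on $\fn$. It is central. The sheaf $\cB$ underlies a mixed Hodge module \cite{BDIKP}, and both $\ka$ and cup product are morphisms of mixed Hodge structures up to Tate twist. So $\fz$ is a sub-Hodge structure of $H^3(X)$. The intersection form polarizes $H^3(X)$, and is thus nondegenerate on $\fz$. Hence $\fg=\fz\op\fg_X$, where $\fg_X=\fz^\perp$.

Ideals below are only assumed to be $\Z/2$-graded. They are automatically sums of weight spaces for $\fh^0$.
\smallskip

\emph{Step 1: an ideal $I$ containing a nonzero even element $h_0+a\in\fh^0\op\fh^2$ contains $\fh^0$.} Suppose first that $h_0\ne0$. Choose a root $\beta$ with $h_0(\beta)\ne0$. As $a$ acts nilpotently, $h_0+a$ acts invertibly on $\fg_\beta$, so $\fg_\beta\subset I$. Take homogeneous $y\in\fg_\beta$ and $x\in\fg_{-\beta}$ with $(y,x)=1$. By invariance, $[y,x]=\beta\in\fh^2$. So we may assume that $h_0=0$ and $a\ne0$.

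Take any ample class, and let $H,\beta,\bP$ be as in \S\ref{s52}. By Proposition \ref{propnonzero} there is a homogeneous $x\in\fg_{-\beta}$ with $([\bP^0],x)=1$. Put $y=[\bP^2]\in\fg_\beta$. The element $[[a,y],x]$ of $I$ has degree zero, so it lies in $\fh^0$. For $b\in\fh^2$, equation \eqref{eqincidence} gives
\[
\bigl(b,[[a,y],x]\bigr)=\bigl([b,[a,y]],x\bigr)=(H\cdot a)(H\cdot b).
\]
Thus $(H\cdot a)H\in I$. The ample classes with $H\cdot a\ne0$ span $H^2(X)$, so $\fh^0\subset I$.
\smallskip

\emph{Step 2: an ideal contained in $\fh$ lies in $\fz$.} Such an ideal acts by zero on $\fn$. By Step 1 it has no even part, since $\fh^0$ acts nontrivially.
\smallskip

\emph{Step 3.} Let $I$ be a nonzero ideal of $\fg_X$, and hence of $\fg$. By Step 2, it contains a nonzero $y$ of pure parity in some root space. Choose $x$ of the same parity in the opposite root space, with $(y,x)\ne0$. Then $[y,x]\in\fh$ is even. It is nonzero, as it pairs nontrivially with $\fh^0$.

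By Step 1, $I$ contains $\fh^0$, and so contains all root spaces. Then $I^\perp$ is an ideal contained in $\fh$, and $I^\perp\subset\fz$ by Step 2. Therefore $I=\fg_X$. \qed

\subsection{Proof of Theorem \ref{thmC}}
\label{s55}

On $\fg_\ga$ we have $L=\ad(\ga)$. Suppose $x\in\fg^i_\ga$ and $Lx\ne0$. Choose $x^*\in\fg_{-\ga}^{-i}$ with $(Lx,x^*)=1$. Then $h=[x,x^*]$ lies in $\fh^0$, and $h(\ga)=1$ by invariance. So $h$ acts on $\fg_{k\ga}$ as multiplication by $k$.

For (a), choose $x$ with $y=L^2x\ne0$. Then $[x^*,y]$ has charge zero and degree 4, so it vanishes. By induction,
\[
[x^*,(\ad x)^ky]=c_k(\ad x)^{k-1}y,\qquad c_0=0,\quad c_k=(-1)^i(c_{k-1}-k).
\]
Thus $c_k=-k(k+1)/2$ for $i$ even, and $c_k=\lceil k/2\rceil$ for $i$ odd. These are nonzero for $k\ge1$. So $(\ad x)^ky$ is a nonzero element of $\fg_{(k+1)\ga}$ for all $k\ge0$.

For (b), choose $x$ with $L^{2q-1}x\ne0$. Put $x_j=L^{2j}x$ for $0\le j<q$, and define $x_j^*$ and $h_j$ as above. For $j\ne j'$, the bracket $[x_j,x_{j'}^*]$ has charge zero and degree $4(j-j')$, so it vanishes. Hence $x_j,-x_j^*,-h_j$ satisfy the Chevalley relations for the $q\times q$ matrix with all entries $-1$.

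The subalgebra generated by the $x_j$ therefore surjects onto the positive part of the Borcherds superalgebra of this matrix. That algebra has no Serre relations, so its positive part is free \cite{Bor,Ray}. This proves (b).

Finally, let $Z$ be as in the last part of the theorem. Then a shift of $H^*(Z)$ is a summand of $\fn_\ga$. Restrict \eqref{eqr} to the diagonal of $Z$. Using $H^1(Z)=0$ and Theorem \ref{thmBBBJ}(a), we get $2\ka(\ga)=c_1(K)=-2c_1(Z)$. So $L$ acts on this summand as $-c_1(Z)$. \qed

\end{document}
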